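# Every pseudo-Anosov mapping class has infinite order in some quantum representation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Andersen, Masbaum and Ueno conjectured that pseudo-Anosov mapping classes have infinite order in quantum representations at large level. We prove their statement, for every pseudo-Anosov class on every surface, for an explicit sequence of unitary modular categories. Hence a mapping class has finite order in all Reshetikhin–Turaev representations if and only if it has no pseudo-Anosov part. For the SO(3) representations themselves, we prove the conjecture at prime levels for every mapping class of a surface with boundary that has a homological eigenvalue off the unit circle. This includes generic mapping classes. The proofs combine a new arithmetic obstruction with homotopy quantum field theory.

## 1. Introduction

Surfaces are compact, connected and oriented, and $\mathrm{Mod}(\Sigma)$ fixes $\partial\Sigma$ pointwise. A modular category $\mathcal M$ over $\mathbb C$ gives a projective representation of $\mathrm{Mod}(\Sigma)$ for each coloring of the boundary components by simple objects. Call $f$ **$\mathcal M$-finite** if it has finite order in all these representations. Otherwise, say that $f$ has **infinite order in $\mathcal M$**.

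Let $\mathcal C_r$ be the SO(3) modular category at odd level $r$ [BHMV]. In its usual SO(3) form, the conjecture of [AMU] is the following.

**AMU conjecture.** If $f$ has a pseudo-Anosov part, then $f$ has infinite order in $\mathcal C_r$ for all large $r$.

### Previous results

The conjecture is known in these cases:

- the four-holed sphere [AMU] and the one-holed torus [Sa];
- certain classes on holed spheres, for example [EJ];
- certain point-pushing maps [MS];
- families of monodromies whose mapping tori have exponentially growing Turaev–Viro invariants [DK1, DK2].

In 2026 Detcherry [De] proved it at prime levels for the derived subgroup of the Johnson kernel. This gave the first pseudo-Anosov examples on closed surfaces. Andersen [An] showed that quantum representations determine the Nielsen–Thurston type, by an asymptotic criterion that does not give infinite order.

To my knowledge, on no surface of genus at least two was it known that every pseudo-Anosov class has infinite order in *some* modular category. Nor was the SO(3) statement known for generic classes, even at prime levels.

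### New results

Throughout, $p\ge5$ is prime. Put
$$\mathcal Z_{p,n}=Z\big(\mathcal C_p^{\boxtimes n}\rtimes S_n\big),$$
where $Z$ is the Drinfeld center. This is a unitary modular category.

**Theorem A.** Let $\chi(\Sigma)<0$ and $f\in\mathrm{Mod}(\Sigma)$. The following are equivalent.

1. $f$ has a pseudo-Anosov part.
2. $f$ has infinite order in some modular category.
3. There are $p_0,n_0$ such that $f$ has infinite order in $\mathcal Z_{p,n}$ for all primes $p\ge p_0$ and all $n\ge n_0$.

In particular, the AMU statement holds on all these surfaces for the single sequence $(\mathcal Z_{p,p})_p$.

The next two theorems concern the original conjecture. If $\Sigma$ has genus $g$, let $f_*\in\mathrm{Sp}(2g,\mathbb Z)$ be the action of $f$ on the first homology of the surface obtained by capping the boundary with discs. Let $\Delta_f$ be its characteristic polynomial, with roots $\lambda_1^{\pm1},\dots,\lambda_g^{\pm1}$.

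**Theorem B.** Let $\partial\Sigma\neq\emptyset$ and $g\ge1$. If $p\ge 2g+1$ and $f$ is $\mathcal C_p$-finite, then $\Delta_f$ is congruent modulo $p$ to a product of cyclotomic polynomials.

Consequently, suppose that $f_*$ has an eigenvalue off the unit circle, and choose $k$ with $|\operatorname{tr}f_*^k|>2g$. Then $f$ has infinite order in $\mathcal C_p$ for every prime $p>|\operatorname{tr}f_*^k|+2g$.

This covers the monodromy of every fibered knot whose Alexander polynomial is not a product of cyclotomic polynomials. For the figure-eight knot it gives all primes $p\ge7$.

**Theorem C.** Let $\Sigma$ be closed of genus $g\ge3$.

1. Suppose that $f_*$ has an eigenvalue off the unit circle and an eigenvalue that is a root of unity. Then $f$ has infinite order in $\mathcal C_p$ for all large primes $p$.
2. Suppose that $\lambda_1,\dots,\lambda_g$ are multiplicatively independent. Then $f$ has infinite order in $\mathcal C_p$ for all large primes $p$ whose Frobenius acts on the roots of $\Delta_f$ neither as the identity nor as inversion. These primes have density at least $1-2/|\mathrm{Gal}(\Delta_f)|$.

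For $g\geq2$ and a long random word $f$ in a finite symmetric generating set, $\Delta_f$ has the maximal Galois group $\{\pm1\}\wr S_g$ with probability tending to one [JKZ]. In that case no $\lambda_i$ is a root of unity, so some eigenvalue lies off the unit circle by Kronecker's theorem. Inverting one root at a time shows that the $\lambda_i$ are multiplicatively independent. Thus Theorems B and C(2) apply to generic mapping classes.

The SO(3) conjecture itself is not proved in full here. We say nothing about composite levels, and Theorems B and C do not cover classes whose homological eigenvalues are all roots of unity. Theorem A has no restriction on $f$.

### Method

The idea we take from Turaev and Virelizier's surgery HQFT [TV3] is that a $G$-modular category refines quantum invariants to manifolds with flat $G$-bundles. For $G=S_n$ these bundles are the $n$-sheeted covers. Averaging a suitable HQFT over all bundles gives one ordinary TQFT that sees all such covers, and positivity prevents cancellation among them. This reduces Theorem A to finding one finite cover on which a lift of a power of $f$ has infinite order. The relation between permutation orbifolds and covers goes back to Bantay [Ba]; see also [BS, SW].

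By Liu's theorem [Liu], some lift has a homological eigenvalue off the unit circle. Theorem C(1) converts such an eigenvalue into infinite order. Like Detcherry [De], we reduce modulo $1-\zeta_p$. He obstructs $p$-torsion by a Minkowski argument. We use instead that the prime-to-$p$ part of a finite-order matrix over $\mathbb Z[\zeta_p]$ has rational trace. We compute this trace using a theorem of Gilmer and Masbaum.

## 2. Preliminaries

We use the following standard facts about a modular category $\mathcal M$ [Tu, BK].

Cutting along a curve decomposes the TQFT space as a sum over simple objects. The Dehn twist along the curve has a linear lift acting on each summand by the corresponding twist coefficient. By Vafa's theorem this lift has finite order.

Write $f$ as a word in Dehn twists, and call the product of these lifts a *standard lift* of $f$. Its determinant is a root of unity. Hence it has finite order if and only if its projective class does.

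If $\Sigma$ is closed, let $M(f)$ be the mapping torus. The invariant $\tau_{\mathcal M}(M(f))$, normalized by $\tau_{\mathcal M}(S^1\times S^2)=1$, is the trace of a standard lift times a power of a fixed root of unity.

**Lemma 2.1.**

(a) If $f$ has no pseudo-Anosov part, then $f$ is $\mathcal M$-finite.

(b) If $f$ is $\mathcal M$-finite and $\Sigma$ is a subsurface of a closed surface, then the extension $\hat f$ of $f$ by the identity is $\mathcal M$-finite.

*Proof.* (a) A power of $f$ is a product of powers of commuting Dehn twists.

(b) By the gluing axiom, a word for $f$ acts on the space of the closed surface as $\bigoplus_c T_c\otimes\mathrm{id}$. Here $T_c$ is the standard lift for the boundary coloring $c$, and each $T_c$ has finite order. ∎

Now put $d=(p-1)/2$ and let $\zeta$ be a primitive $p$-th root of unity. The simple objects of $\mathcal C_p$ are the colors $2a$ with $0\le a\le d-1$. We choose $\zeta$ so that $\mathcal C_p$ is unitary. Finiteness of order does not depend on this choice.

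Let $\nu(a_1,\dots,a_g)$ be the multiplicity of the unit object in the tensor product of the colors $2a_1,\dots,2a_g$. Put
$$[n]_X=X^{n-1}+X^{n-3}+\dots+X^{1-n}.$$

**Theorem 2.2 (Gilmer–Masbaum).** Let $\Sigma$ be closed of genus $g$.

(a) The standard lifts for $\mathcal C_p$ preserve a free $\mathbb Z[\zeta]$-lattice $\mathcal S$ in the TQFT space, and so are given by matrices over $\mathbb Z[\zeta]$.

(b) Let $g\ge3$. The mapping class group acts on the composition factors of $\mathcal S/(1-\zeta)\mathcal S$ through $\mathrm{Sp}(2g,\mathbb F_p)$. Over $\overline{\mathbb F}_p$, these factors are restrictions of algebraic representations of $\mathrm{Sp}(2g,\overline{\mathbb F}_p)$. The sum of their formal characters is
$$\Theta(X_1,\dots,X_g)=\sum_{0\le a_1,\dots,a_g\le d-1}\nu(a_1,\dots,a_g)\prod_{i=1}^g[d-a_i]_{X_i}.$$

The lattice is constructed in [GM1], and its composition factors are found in [GM2]. The character is given by [GM3, Theorems 1.8 and 1.9], taking $c=0$ and both parities $\varepsilon$. There, a coloring of the lollipop tree with stick colors $2a_i$ and loop colors $a_i+b_i$, where $0\le b_i\le d-1-a_i$, contributes the weight $\sum_i(d-1-a_i-2b_i)e_i$. Summing over colorings gives $\Theta$.

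**Lemma 2.3.** Let $T$ be a standard lift for $\mathcal C_p$ on a closed surface. Suppose that $\gamma(\operatorname{tr}T^k)$, $k\ge1$, is bounded for each $\gamma\in\mathrm{Gal}(\mathbb Q(\zeta)/\mathbb Q)$. Then $T$ has finite order.

*Proof.* The series $\sum_k\operatorname{tr}(\gamma(T)^k)z^k$ converges for $|z|<1$. It is a rational function with a pole at the inverse of each eigenvalue of $\gamma(T)$. So the eigenvalues of $T$ are nonzero algebraic integers all of whose conjugates have modulus at most one. They are roots of unity by Kronecker's theorem. Since $T$ is unitary, it is diagonalizable. ∎

## 3. A rationality constraint

For each $p$, fix a valuation ring $\mathcal O_p$ of $\overline{\mathbb Q}\subset\mathbb C$ with maximal ideal $\mathfrak m_p$ and residue field $\overline{\mathbb F}_p$. The $\lambda_i$ are algebraic units. Let $x_i$ be the unique root of unity of order prime to $p$ such that
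$$x_i\equiv\lambda_i \pmod{\mathfrak m_p}.$$
Let $N$ be the least common multiple of the orders of the $x_i$. Since $\Delta_f$ has integer coefficients, the multiset $\{x_i^{\pm1}\}$ is stable under taking $p$-th powers.

Write $x^k=(x_1^k,\dots,x_g^k)$, and define
$$w(t)=2-t-t^{-1},\qquad \Psi(x)=\sum_{t^p=1,\ t\ne1}\ \frac{w(t)}{\prod_{i=1}^g\big(w(t)-w(x_i)\big)}.$$
The denominators are nonzero because $x_i\neq t^{\pm1}$.

**Proposition 3.1.** Let $\Sigma$ be closed of genus $g\geq3$, and let $f$ be $\mathcal C_p$-finite. Then $\Psi(x)\in\mathbb Q$. Moreover, $\Psi(x^k)=\Psi(x)$ for every integer $k$ prime to $N$.

*Proof.* **Step 1: $\Theta(x)$ is rational.** Let $T$ be a standard lift, of order $p^aN'$ with $p\nmid N'$. Choose $e$ with $e\equiv0\pmod{p^a}$ and $e\equiv1\pmod{N'}$. If $\mu$ is an eigenvalue of $T$, then $\mu^e$ is the root of unity of order prime to $p$ congruent to $\mu$.

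By Theorem 2.2(b), the eigenvalues of $T$ reduce to the values at $\lambda$ of the monomials of $\Theta$, with multiplicity. Therefore $\operatorname{tr}T^e=\Theta(x)$. The left side lies in $\mathbb Q(\zeta)$ and the right side lies in $\mathbb Q(e^{2\pi i/N})$. These fields intersect in $\mathbb Q$.

**Step 2: a closed formula for $\Theta$.** Put $D_a(t)=t^{-a}+\dots+t^a$. The fusion ring of $\mathcal C_p$ is $\mathbb Z[t+t^{-1}]/(D_d)$, with the color $2a$ corresponding to $D_a$. We have
$$w(t)D_a(t)=t^a+t^{-a}-t^{a+1}-t^{-a-1}.$$
Hence the functional $F\mapsto\frac1{2p}\sum_{t^p=1,\,t\ne1}w(t)F(t)$ on the fusion ring takes the value $1$ on $D_0$ and $0$ on $D_1,\dots,D_{d-1}$. This gives the Verlinde formula
$$\nu(a_1,\dots,a_g)=\frac1{2p}\sum_{t^p=1,\ t\neq1}w(t)\prod_iD_{a_i}(t).$$

Put $q_X(z)=1-(X+X^{-1})z+z^2$. Then
$$\sum_{a\ge0}D_a(X)z^a=\frac{1+z}{q_X(z)},\qquad\sum_{n\ge0}[n+1]_Xz^n=\frac1{q_X(z)},$$
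and
$$\frac{1+z}{q_X(z)}-\frac{1+z}{q_t(z)}=\big(w(t)-w(X)\big)\,\frac{z(1+z)}{q_t(z)\,q_X(z)}.$$
Take the coefficient of $z^d$. For $t^p=1$ and $t\ne1$ we have $D_d(t)=0$, so
$$\sum_{a=0}^{d-1}D_a(t)\,[d-a]_X=\frac{D_d(X)}{w(t)-w(X)}.$$
It follows that
$$\Theta(x)=\frac1{2p}\,\Psi(x)\prod_{i=1}^gD_d(x_i).$$

**Step 3: the product is a nonzero integer.** We have $D_d(1)=p$, and $D_d(x_i)^2=w(x_i^p)/w(x_i)$ if $x_i\ne1$. The multisets $\{w(x_i^p)\}$ and $\{w(x_i)\}$ coincide. So $\prod_iD_d(x_i)$ is a power of $p$ up to sign, and $\Psi(x)\in\mathbb Q$.

For the last assertion, apply a Galois automorphism that fixes $\zeta$ and raises the $N$-th roots of unity to the power $k$. ∎

## 4. Proof of Theorem B

Suppose that $f$ is $\mathcal C_p$-finite. Glue a connected surface to all of $\partial\Sigma$ to obtain a closed surface of genus $g+m$. Every sufficiently large $m$ occurs.

The extension $\hat f$ has characteristic polynomial $\Delta_f(t)(t-1)^{2m}$. Indeed, $H_1(\Sigma)$ injects into the homology of the closed surface, and $\hat f$ acts trivially both on the quotient and on the boundary classes. By Lemma 2.1(b), $\hat f$ is $\mathcal C_p$-finite.

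Put $P(W)=\prod_{i=1}^g(W-w(x_i))$ and $\omega_j=w(\zeta^j)$ for $1\le j\le d$. Proposition 3.1 gives
$$\sum_{j=1}^d\frac{\omega_j^{\,1-m}}{P(\omega_j)}\in\mathbb Q\qquad\text{for all large }m.$$
The $\omega_j$ are distinct nonzero elements of $\mathbb Q(\zeta)$. Taking $d$ consecutive values of $m$ and inverting a Vandermonde matrix, we get $P(\omega_j)\in\mathbb Q(\zeta)$ for every $j$.

The polynomial $P$ is monic of degree $g\le d$, so interpolation shows that its coefficients lie in $\mathbb Q(\zeta)$. They are also algebraic integers in $\mathbb Q(e^{2\pi i/N})$. Hence they are integers. Thus
$$\prod_{i=1}^g(t-x_i)(t-x_i^{-1})=(-t)^gP(w(t))$$
is an integer polynomial whose roots are roots of unity. It is a product of cyclotomic polynomials, and it is congruent to $\Delta_f$ modulo $p$.

In particular, $\operatorname{tr}f_*^k$ is congruent modulo $p$ to the integer $\sum_i(x_i^k+x_i^{-k})$, which lies in $[-2g,2g]$. If $|\operatorname{tr}f_*^k|>2g$, this forces $p\le|\operatorname{tr}f_*^k|+2g$. Finally, if $f_*$ has an eigenvalue off the unit circle, then the traces of its powers are unbounded, as in the proof of Lemma 2.3. So a suitable $k$ exists. ∎

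## 5. Proof of Theorem C

On a closed surface we cannot vary the genus. We vary the exponent $k$ in Proposition 3.1 instead.

### 5.1. From congruences to identities

The integer $N$ depends on $p$. The next lemma removes the requirement that $k$ be prime to $N$.

**Lemma 5.1.** Let $E(k)=\sum_{j=1}^Rc_jz_j^k$, where $c_j,z_j$ lie in a field and $z_j\ne0$. Let $N\ge1$. If $E(k)=0$ for all integers $k$ prime to $N$, then $E(k)=0$ for all $k\equiv1\pmod{R!}$.

*Proof.* Along any arithmetic progression, $E$ satisfies a reversible linear recurrence of order $R$. So if it vanishes at $R$ consecutive terms, it vanishes on the whole progression.

We show that $E(k)=0$ whenever all primes dividing $\gcd(k,N)$ exceed $R$. We use induction on the number of these primes. If there are none, this is the hypothesis.

Otherwise, let $\ell$ be one of them, and let $N'$ be the prime-to-$\ell$ part of $N$. For $1\le i\le\ell-1$, the integer $k+iN'$ is prime to $\ell$ and congruent to $k$ modulo $N'$. By induction $E(k+iN')=0$. Since $\ell-1\ge R$, we get $E(k)=0$. ∎

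**Corollary 5.2.** Let $U,V\in\mathbb Q[X_1^{\pm1},\dots,X_s^{\pm1}]$, and let $\lambda$ be an $s$-tuple of algebraic units. Put
$$E(k)=U(\lambda^k)V(\lambda)-U(\lambda)V(\lambda^k).$$
Suppose that for infinitely many $p$ there is $N_p\geq 1$ such that $E(k)\in\mathfrak m_p$ for all $k$ prime to $N_p$. Then there is $L\ge1$ such that $E(k)=0$ for all $k\equiv1\pmod L$.

*Proof.* Write $E(k)=\sum_{j=1}^Rc_jz_j^k$, with the $z_j$ monomials in $\lambda$. This expression is independent of $p$, and $c_j\in\mathcal O_p$ for large $p$. Fix $k\equiv1\pmod{R!}$. By Lemma 5.1, applied in the residue fields, $E(k)\in\mathfrak m_p$ for infinitely many $p$. An algebraic number with this property is zero. ∎

### 5.2. Proof of part (1)

**Lemma 5.3.** For each $n\ge0$ there is a rational number $\beta_n>0$ such that, for all large $p$,
$$\sum_{t^p=1,\ t\ne1}w(t)^{-n}\equiv-\beta_n\pmod{\mathfrak m_p}.$$

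*Proof.* For $n=0$ take $\beta_0=1$. For $n\ge1$, apply the residue theorem to
$$w(t)^{-n}\,\frac{p}{t^p-1}\,\frac{dt}t,$$
whose only poles are the $p$-th roots of unity. Substitute $t=e^z$ near $t=1$. The sum is then minus the constant term of
$$w(e^z)^{-n}\,\frac{pz}{e^{pz}-1}.$$
This constant term is a polynomial in $p$ with rational coefficients. Let $\beta_n$ be its value at $p=0$, which is the constant term of $w(e^z)^{-n}$.

Setting $z=i\theta$, we see that $\beta_n$ is the constant term of $(2\sin(\theta/2))^{-2n}$. It is positive because $\theta/\sin\theta$ is a power series in $\theta^2$ with positive coefficients. ∎

Replace $f$ by a power so that $1$ is its only eigenvalue that is a root of unity. Let its multiplicity be $2m\ge2$. Let the other eigenvalues be $\lambda_1^{\pm1},\dots,\lambda_s^{\pm1}$, where $s=g-m$. Define
$$\Lambda(X_1,\dots,X_s)=\frac1{\prod_{i=1}^s w(X_i)}\sum_{r=0}^{m-1}\beta_{m-1-r}\;h_r\!\left(\frac1{w(X_1)},\dots,\frac1{w(X_s)}\right),$$
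where $h_r$ is the complete homogeneous symmetric polynomial of degree $r$. This rational function does not depend on $p$.

For large $p$ we have $x_i\ne1$ for $i\le s$, so these $w(x_i)$ are units of $\mathcal O_p$. By definition,
$$\Psi(x)=(-1)^s\sum_{t^p=1,\ t\neq1}\frac{w(t)^{1-m}}{\prod_{i=1}^s\big(w(x_i)-w(t)\big)}.$$
Expand the reciprocal of the product in powers of $w(t)$ up to degree $m-1$. The remainder lies in $w(t)^m\mathcal O_p$. Since $w(t)\in\mathfrak m_p$, it contributes an element of $\mathfrak m_p$ to the sum. Lemma 5.3 gives
$$\Psi(x)\equiv(-1)^{s+1}\Lambda(x)\equiv(-1)^{s+1}\Lambda(\lambda)\pmod{\mathfrak m_p}.$$
For $k$ prime to $N$ we still have $x_i^k\ne1$ for $i\le s$. So the same congruence holds with $x^k,\lambda^k$ in place of $x,\lambda$.

Suppose that $f$ is $\mathcal C_p$-finite for infinitely many $p$. For the large ones, Proposition 3.1 gives $\Lambda(\lambda^k)\equiv\Lambda(\lambda)$ for all $k$ prime to $N$. Apply Corollary 5.2 with $V=\prod_iw(X_i)^m$ and $U=V\Lambda$. We obtain $L$ such that
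$$\Lambda(\lambda^k)=\Lambda(\lambda)\qquad\text{for all }k\equiv1\pmod L.\tag{1}$$

We now show that (1) is impossible. If $|\lambda_i|=1$, the sequence $(\lambda_i^{1+Lj})_j$ is equidistributed on the circle, because $\lambda_i$ is not a root of unity. So for small $\eta>0$ there is an infinite set $K$ of positive integers $k\equiv1\pmod L$ such that
$$w(\lambda_i^k)=|1-\lambda_i^k|^2\ge\eta$$
for all such $i$ simultaneously. If $|\lambda_i|\ne1$, then $|w(\lambda_i^k)|\to\infty$. By hypothesis, at least one index is of this second kind.

Let $k\to\infty$ in $K$. Each $1/w(\lambda_i^k)$ either stays in $(0,1/\eta]$ or tends to zero. All the $\beta_n$ are positive. So the sum over $r$ in $\Lambda(\lambda^k)$ is bounded, and it differs by $o(1)$ from a real number that is at least $\beta_{m-1}$. The prefactor is nonzero and tends to zero.

Hence $\Lambda(\lambda^k)$ is eventually nonzero and tends to zero. This contradicts (1). ∎

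### 5.3. Proof of part (2)

The $2g$ eigenvalues are distinct, so for large $p$ the $x_i^{\pm1}$ are distinct. Write $x_i^p=x_{\pi(i)}^{\epsilon_i}$ with $\pi\in S_g$ and $\epsilon_i=\pm1$. The signed permutation $(\pi,\epsilon)$ is the action of Frobenius on the roots.

Put $y(X)=(X+1)/(X-1)$. Differentiating the logarithm of
$$\prod_{t^p=1}(X+X^{-1}-t-t^{-1})=X^p+X^{-p}-2$$
with respect to $X+X^{-1}$ gives
$$\sum_{t^p=1}\frac{w(X)}{w(t)-w(X)}=-p\,\frac{y(X^p)}{y(X)}.$$
We may include $t=1$ in the sum defining $\Psi$, since it contributes zero. Partial fractions in $w(t)$, together with $y(X^{-1})=-y(X)$, then give $\Psi(x)=-p\,R_{\pi,\epsilon}(x)$, where
$$R_{\pi,\epsilon}(X)=\sum_{i=1}^g\frac{\epsilon_i\,y(X_{\pi(i)})}{y(X_i)\prod_{j\ne i}\big(w(X_i)-w(X_j)\big)}.$$
The same formula holds for $x^k$ when $k$ is prime to $N$.

Suppose that $f$ is $\mathcal C_p$-finite for infinitely many $p$ with the same $(\pi,\epsilon)$. Write $R_{\pi,\epsilon}=U/V$ with
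$$V=\prod_i(X_i^2-1)\prod_{i<j}\big(w(X_i)-w(X_j)\big).$$
Then $U$ is a Laurent polynomial and $V(\lambda)\ne0$. By Proposition 3.1 and Corollary 5.2, the Laurent polynomial $U(X)V(\lambda)-U(\lambda)V(X)$ vanishes at $\lambda^{1+Lj}$ for all $j$.

By multiplicative independence, distinct monomials take distinct values at $\lambda^L$. A Vandermonde argument shows that this Laurent polynomial is zero. So $R_{\pi,\epsilon}$ is constant.

If $\pi(i)\ne i$, then the $i$-th summand has a pole along $X_i=-1$, and no other summand does. Hence $\pi$ is the identity. If now $\epsilon_i\ne\epsilon_j$, there is a pole along $w(X_i)=w(X_j)$. So all the signs agree, and Frobenius acts as the identity or as inversion.

There are finitely many pairs $(\pi,\epsilon)$, so this proves the first assertion. The density bound follows from Chebotarev's theorem. ∎

## 6. An HQFT that evaluates covers

Let $\mathcal C$ be a unitary fusion category, and let $S_n$ act on $\{1,\dots,n\}$ on the right. The category $\mathcal A=\mathcal C^{\boxtimes n}\rtimes S_n$ consists of direct sums of objects $(X_1,\dots,X_n;\sigma)$, with $X_i\in\mathcal C$ and $\sigma\in S_n$. Morphisms and tensor products are given by
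$$\mathrm{Hom}\big((X;\sigma),(Y;\sigma')\big)=\delta_{\sigma,\sigma'}\bigotimes_i\mathrm{Hom}_{\mathcal C}(X_i,Y_i),$$
$$(X;\sigma)\otimes(Y;\sigma')=\big((X_i\otimes Y_{i\sigma})_i\,;\ \sigma\sigma'\big).$$
The dual of $(X;\sigma)$ is $(Y;\sigma^{-1})$, where $Y_{i\sigma}=X_i^*$. Associators and duality morphisms are tensor products of those of $\mathcal C$.

Thus $\mathcal A$ is an $S_n$-graded unitary fusion category. Traces in $\mathcal A$ are products of traces in $\mathcal C$, and $\dim\mathcal A=n!\,(\dim\mathcal C)^n$. The center $Z(\mathcal A)$ is unitary modular [Mü].

The graded center $\mathcal B=Z_{S_n}(\mathcal A)$ is $S_n$-modular [TV2]. By [TV3], it gives a surgery invariant $\tau_{\mathcal B}(M,\alpha)$ of closed connected oriented 3-manifolds $M$ with a homomorphism $\alpha\colon\pi_1M\to S_n$. Let $M_\alpha$ be the associated $n$-sheeted cover, which may be disconnected. Write $TV$ for the Turaev–Viro–Barrett–Westbury invariant.

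**Proposition 6.1.** We have $\tau_{\mathcal B}(M,\alpha)=TV_{\mathcal C}(M_\alpha)$, and
$$\tau_{Z(\mathcal A)}(M)=\frac1{n!}\sum_{\alpha\colon\pi_1M\to S_n}TV_{\mathcal C}(M_\alpha).\tag{2}$$

This is a form of the orbifold principle credited in the introduction. We prove the version we need.

*Proof.* Triangulate $M$ with $v$ ordered vertices. By [BW],
$$TV_{\mathcal A}(M)=(\dim\mathcal A)^{-v}\sum_\ell W(\ell),$$
where $\ell$ runs over labelings of the edges by simple objects. To a triangle $012$ one attaches the space $\mathrm{Hom}(\ell_{02},\ell_{01}\otimes\ell_{12})$ and its dual under the trace pairing. To a tetrahedron one attaches the tensor given by the trace of the composite of four face morphisms. The weight $W(\ell)$ is the contraction of these tensors, multiplied by the dimensions of all the edge labels.

If $W(\ell)\ne0$, the degrees of the labels satisfy $\sigma_{02}=\sigma_{01}\sigma_{12}$ on each triangle. So they form a cocycle $\sigma$. It defines a triangulated cover $M_\alpha$ with vertices $(u,i)$, in which an edge $u<u'$ lifts to the edges from $(u,i)$ to $(u',i\sigma_{uu'})$. Order these vertices lexicographically.

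The $\mathcal A$-labelings of degree $\sigma$ correspond bijectively to the $\mathcal C$-labelings of $M_\alpha$. Namely, if $\ell_{uu'}=(X^{uu'};\sigma_{uu'})$, label the lift starting at $(u,i)$ by $X_i^{uu'}$. The space of a triangle is then
$$\bigotimes_i\mathrm{Hom}_{\mathcal C}\big(X^{02}_i,\ X^{01}_i\otimes X^{12}_{i\sigma_{01}}\big),$$
which is the tensor product of the spaces of its $n$ lifts. Composition, traces and dimensions in $\mathcal A$ are computed factor by factor. So $W(\ell)$ is the weight of the corresponding labeling of $M_\alpha$. Since $M_\alpha$ has $nv$ vertices,
$$(\dim\mathcal C)^{-nv}\sum_{\deg\ell=\sigma}W(\ell)=TV_{\mathcal C}(M_\alpha).\tag{3}$$

The left side of (3) is the state-sum HQFT invariant of [TV1]. It equals $\tau_{\mathcal B}(M,\alpha)$ by [TV4].

Each homomorphism $\alpha$ is the holonomy of exactly $(n!)^{v-1}$ cocycles. Summing (3) over cocycles therefore shows that $TV_{\mathcal A}(M)$ is the right side of (2). Finally, $TV_{\mathcal A}=\tau_{Z(\mathcal A)}$ by [TV0]. ∎

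## 7. Proof of Theorem A

We use two results from 3-manifold topology.

- **Liu [Liu].** If a surface homeomorphism has a pseudo-Anosov part, then it has a lift to a connected finite cover with homological spectral radius greater than one.
- **Virtual Betti numbers** (Agol, Wise, Kojima, Luecke; see [Ag] and [AFW]). A closed orientable irreducible 3-manifold whose fundamental group is not virtually solvable has finite covers with arbitrarily large first Betti number.

**Proposition 7.1 (virtual AMU).** Let $\Sigma$ be closed of genus at least two, and let $f$ have a pseudo-Anosov part. Then some power $f^e$, $e\ge1$, has a lift $f'$ to a connected finite cover $\Sigma'$ such that $f'$ has infinite order in $\mathcal C_p$ for all large primes $p$.

*Proof.* Let $\tilde f$ be a lift to $\tilde\Sigma$ as in Liu's theorem. The mapping torus $M(\tilde f)$ is irreducible, and its fundamental group contains $\pi_1\tilde\Sigma$. So it has a connected finite cover $M'$ with $b_1(M')\ge4$.

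Pulling back the fibration gives $M'=M(f')$, where $f'$ lifts a power $\tilde f^e$ to a connected finite cover $\Sigma'$ of $\tilde\Sigma$. The map $H_1(\Sigma';\mathbb Q)\to H_1(\tilde\Sigma;\mathbb Q)$ is onto, so $f'_*$ has an eigenvalue off the unit circle. Also
$$\dim\ker(f'_*-1)=b_1(M')-1\ge3.$$
Thus $1$ is an eigenvalue and $\Sigma'$ has genus at least three. Theorem C(1) applies. ∎

*Proof of Theorem A.* Clearly statement 3 implies statement 2, and statement 2 implies statement 1 by Lemma 2.1(a). We prove that statement 1 implies statement 3.

If $\Sigma$ has boundary, glue a connected surface of genus two to all of it and extend $f$ by the identity. The extension still has a pseudo-Anosov part. By Lemma 2.1(b) it suffices to treat the extension. So assume that $\Sigma$ is closed.

Take $e,\Sigma',f'$ from Proposition 7.1. Let $n_0$ be the degree of $\Sigma'\to\Sigma$, and choose $p_0$ so that $f'$ has infinite order in $\mathcal C_p$ for all $p\ge p_0$. Fix $p\ge p_0$ and $n\ge n_0$, and suppose that $f$ is $\mathcal Z_{p,n}$-finite. Then
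$$A_k=\tau_{\mathcal Z_{p,n}}(M(f^k)),\qquad k\ge1,$$
takes only finitely many values.

**Positivity.** For a modular category, $TV(Y)=\tau(Y)\tau(-Y)$ by the Turaev–Walker theorem [Tu]. Let $\varphi$ be a mapping class of a closed surface, with standard lift $T_\varphi$ for $\mathcal C_p$. Then $TV_{\mathcal C_p}(M(\varphi))=|\operatorname{tr}T_\varphi|^2$. Every $\gamma\in\mathrm{Gal}(\mathbb Q(\zeta)/\mathbb Q)$ commutes with complex conjugation, so
$$\gamma\big(TV_{\mathcal C_p}(M(\varphi))\big)=|\gamma(\operatorname{tr}T_\varphi)|^2\ge0.$$

Every finite cover of $M(f^k)$ is a disjoint union of mapping tori, and $TV$ is multiplicative under disjoint union. Hence every term of (2) remains nonnegative after applying any $\gamma$. Put $B=n!\max_{k,\gamma}\gamma(A_k)$. Then
$$0\le\gamma\big(TV_{\mathcal C_p}(Y)\big)\le B\tag{4}$$
for all $\gamma$, all $k$, and every $n$-sheeted cover $Y$ of $M(f^k)$.

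**Two choices of cover.** Let $T$ and $T'$ be standard lifts of $f$ and $f'$ for $\mathcal C_p$. For the trivial cover, (4) gives
$$|\gamma(\operatorname{tr}T^k)|^{2n}\le B.$$
By Lemma 2.3, $T$ has finite order, say $b$.

Next, for $j\ge1$, let $Y$ be the disjoint union of $M(f'^{\,bj})$ and $n-n_0$ copies of $M(f^{ebj})$. This is an $n$-sheeted cover of $M(f^{ebj})$. Since $T^{ebj}$ is the identity, each of the extra copies contributes a positive integer factor to $TV_{\mathcal C_p}(Y)$. So (4) gives
$$|\gamma(\operatorname{tr}T'^{\,bj})|^2\le B\qquad\text{for all }j\text{ and }\gamma.$$
By Lemma 2.3, $T'^{\,b}$ has finite order. This contradicts the choice of $p$. ∎

## References

[Ag] I. Agol, *The virtual Haken conjecture*, Doc. Math. 18 (2013).

[An] J. E. Andersen, *The Nielsen–Thurston classification of mapping classes is determined by TQFT*, J. Math. Kyoto Univ. 48 (2008).

[AMU] J. E. Andersen, G. Masbaum, K. Ueno, *Topological quantum field theory and the Nielsen–Thurston classification of M(0,4)*, Math. Proc. Cambridge Philos. Soc. 141 (2006).

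[AFW] M. Aschenbrenner, S. Friedl, H. Wilton, *3-Manifold Groups*, EMS, 2015.

[BK] B. Bakalov, A. Kirillov, *Lectures on Tensor Categories and Modular Functors*, AMS, 2001.

[Ba] P. Bantay, *Permutation orbifolds*, Nuclear Phys. B 633 (2002).

[BS] T. Barmeier, C. Schweigert, *A geometric construction for permutation equivariant categories from modular functors*, arXiv:1004.1825.

[BW] J. Barrett, B. Westbury, *Invariants of piecewise-linear 3-manifolds*, Trans. Amer. Math. Soc. 348 (1996).

[BHMV] C. Blanchet, N. Habegger, G. Masbaum, P. Vogel, *Topological quantum field theories derived from the Kauffman bracket*, Topology 34 (1995).

[De] R. Detcherry, *The Andersen–Masbaum–Ueno conjecture for the derived subgroup of the Johnson kernel*, arXiv:2603.29397.

[DK1] R. Detcherry, E. Kalfagianni, *Quantum representations and monodromies of fibered links*, arXiv:1711.03251.

[DK2] R. Detcherry, E. Kalfagianni, *Cosets of monodromies and quantum representations*, arXiv:2001.04518.

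[EJ] J. K. Egsgaard, S. F. Jørgensen, *The homological content of the Jones representations at q = −1*, arXiv:1402.6059.

[GM1] P. Gilmer, G. Masbaum, *Integral lattices in TQFT*, Ann. Sci. École Norm. Sup. 40 (2007).

[GM2] P. Gilmer, G. Masbaum, *Irreducible factors of modular representations of mapping class groups arising in integral TQFT*, Quantum Topol. 5 (2014), 225–258.

[GM3] P. Gilmer, G. Masbaum, *An application of TQFT to modular representation theory*, Invent. Math. 210 (2017), 501–530; arXiv:1606.09532.

[JKZ] F. Jouve, E. Kowalski, D. Zywina, *Splitting fields of characteristic polynomials of random elements in arithmetic groups*, Israel J. Math. 193 (2013).

[Liu] Y. Liu, *Virtual homological spectral radii for automorphisms of surfaces*, J. Amer. Math. Soc. 33 (2020); arXiv:1710.05039.

[MS] J. Marché, R. Santharoubane, *Asymptotics of quantum representations of surface groups*, Ann. Sci. Éc. Norm. Supér. 54 (2021).

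[Mü] M. Müger, *From subfactors to categories and topology II*, J. Pure Appl. Algebra 180 (2003).

[Sa] R. Santharoubane, *Limits of the quantum SO(3) representations for the one-holed torus*, arXiv:1202.1813.

[SW] C. Schweigert, L. Woike, *Extended homotopy quantum field theories and their orbifoldization*, arXiv:1802.08512.

[Tu] V. Turaev, *Quantum Invariants of Knots and 3-Manifolds*, de Gruyter, 1994.

[TV0] V. Turaev, A. Virelizier, *On two approaches to 3-dimensional TQFTs*, arXiv:1006.3501.

[TV1] V. Turaev, A. Virelizier, *On 3-dimensional homotopy quantum field theory I*, arXiv:1202.6292.

[TV2] V. Turaev, A. Virelizier, *On the graded center of graded categories*, arXiv:1208.5696.

[TV3] V. Turaev, A. Virelizier, *Surgery HQFT*, arXiv:1303.1331.

[TV4] V. Turaev, A. Virelizier, *On 3-dimensional homotopy quantum field theory III: comparison of two approaches*, arXiv:1911.10257.
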